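\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{rema}[prop]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Mor}{Mor}

\title[Covering families of $\Gm$-curves]{Affine varieties not of log general type are covered by $\Gm$-curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

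\begin{document}

\begin{abstract}
We prove that a complex affine variety fails to be of log general type if and only if each of its points lies in the image of a non-constant morphism from $\Gm$. More generally, a smooth variety with SNC compactification $(X,D)$ carries a covering family of such curves if and only if $K_X+tD$ fails to be pseudo-effective for every $t<1$. As an application, we show that affine varieties which are hyperbolic in the analytic or the arithmetic sense are of log general type.
\end{abstract}

\maketitle

\section{Introduction}

Our ground field is $\CC$, and varieties are irreducible and quasi-projective. An SNC compactification of a smooth variety $U$ is a smooth projective variety $X$ with a reduced simple normal crossing divisor $D$ such that $U=X\setminus D$. We call $U$ {\it of log general type} if $K_X+D$ is big. A singular variety is of log general type if a resolution of it is.

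Lang \cite{Lang86} and Vojta \cite{Vojta87} proposed that this condition governs entire curves and integral points. The simplest obstructions to hyperbolicity are the following curves:

\begin{defi}
A {\it $\Gm$-curve} on a variety $V$ is a non-constant morphism $\Gm\to V$. We call $V$ {\it $\Gm$-uniruled} if there are a variety $T$ of dimension $\dim V-1$ and a dominant morphism $T\times\Gm\to V$.
\end{defi}

One half of Lang's conjectural picture says that a variety which is not of general type is swept out by images of algebraic groups; see \cite{Lang86, Jav20}, and \cite{CDY22} for the quasi-projective setting. For projective varieties this is open, already for Calabi--Yau threefolds. A morphism from a connected algebraic group to an affine variety factors through a linear group, so in the affine case the prediction reads as follows.

\begin{conj}\label{conj:lang}
An affine variety of positive dimension which is not of log general type is $\Gm$-uniruled.
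\end{conj}

For surfaces of log Kodaira dimension $-\infty$ or $1$ this is part of the structure theory of open surfaces (\cite{KM99, Miy01}). In higher dimension, Lu and Zhang \cite{LZ17} and Svaldi \cite{Sva19} derive positivity of $K_X+D$ from the absence of special curves, but they also impose hypotheses on the strata of $D$. The closest result is the recent logarithmic bend-and-break theorem of Chen and Tseng \cite{CT26}, which produces affine lines when $K_X+D$ is not pseudo-effective. It gives no curves when $K_X+D$ is nef, and in particular none on log Calabi--Yau varieties.

We prove Conjecture~\ref{conj:lang} in every dimension.

\begin{theo}\label{theo:affine}
Let $V$ be an affine variety of positive dimension, possibly singular. The following are equivalent:
\begin{enumerate}
\item $V$ is not of log general type;
\item $V$ is $\Gm$-uniruled;
\item every point of $V$ lies on a $\Gm$-curve.
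\end{enumerate}
Conditions (1) and (2) are also equivalent when $V$ is only quasi-affine.
\end{theo}

This follows from a numerical criterion valid for all smooth varieties. For $D=0$ it is the characterization of uniruledness in \cite{BDPP13}.

\begin{theo}\label{theo:criterion}
Let $U$ be a smooth variety of positive dimension with SNC compactification $(X,D)$. Then $U$ is $\Gm$-uniruled if and only if, for every $t\in[0,1)$, the divisor $K_X+tD$ is not pseudo-effective.
\end{theo}

The criterion applies to log Calabi--Yau pairs with non-zero boundary, with no restriction on their singularities.

\begin{coro}\label{coro:logCY}
Let $Y$ be a normal projective variety of dimension $n$, let $H$ be an ample divisor, and let $B\neq0$ be a reduced divisor with $(K_Y+B)\cdot H^{n-1}\le0$. Then $Y^{\mathrm{sm}}\setminus B$ is $\Gm$-uniruled.
\end{coro}

The curves are easy to see when $B\subset\PP^n$ has degree $n+1$. The lines through a point depend on $n-1$ parameters, which is just enough to make $n$ of their intersection points with $B$ coincide. In general one would like to force contact points to collide in the same way. However, the curve may then break, and the component through the given point may meet the boundary at new points.

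Our main observation is that no new points appear when the family carries a suitable vector field.

\begin{theo}\label{theo:etale}
Let $V$ and $N$ be smooth varieties, let $C\subset\Gm$ be a non-empty open subset with coordinate $z$, and let $\Phi:N\times C\to V$ be a morphism such that
\begin{itemize}
\item $(\Phi,z):N\times C\to V\times C$ is \'etale; and
\item for general $\nu\in N$, the map $\Phi(\nu,-)$ does not extend to a morphism $C\cup\{0\}\to V$.
\end{itemize}
Then $V$ is $\Gm$-uniruled.
\end{theo}

We construct such families on the fibers of an auxiliary Mori fiber space, starting from free rational curves. Here we rely on two recent preprints. The first settles a conjecture going back to \cite{KM99}; free curves of higher genus had been found earlier in \cite{JLR25}.

\begin{theo}[{\cite[Theorem 1.1]{Xu26}}]\label{theo:xu}
Let $F$ be a klt Fano variety. There is a non-constant morphism $f:\PP^1\to F^{\mathrm{sm}}$ such that $f^*T_F$ is globally generated.
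\end{theo}

\begin{theo}[{\cite[Theorem 1.1]{CT26}}]\label{theo:ct}
Let $X$ be a smooth projective variety, $D$ a reduced SNC divisor, and $\Gamma\not\subset D$ an integral curve with $(K_X+D)\cdot\Gamma<0$. For all but finitely many $x\in\Gamma$ there is a non-constant morphism $\Aff^1\to X\setminus D$ sending $0$ to $x$.
\end{theo}

\begin{rema}
Keel and Yu \cite{KY23} count rational curves and non-archimedean cylinders on affine log Calabi--Yau varieties containing a torus. Two ideas used below come from their work: the map recording the modulus of the domain and the value at a marked point should be \'etale, and cylinders should be sought near a puncture. Our argument needs neither a torus nor an affine target.
\end{rema}

As an application, we obtain for affine varieties the implications from hyperbolicity to log general type predicted in \cite{Lang86, Vojta87, Kob98}.

\begin{coro}\label{coro:hyperbolic}
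Let $V\subset\Aff^r$ be a closed subvariety of positive dimension.
\begin{enumerate}
\item The union of the positive-dimensional closed subvarieties of $V$ that are not of log general type is the union of the $\Gm$-curves on $V$. In particular, if every holomorphic map $\CC\to V$ is constant, then all these subvarieties are absent.
\item If $V$ is smooth and not of log general type, then its Kobayashi--Eisenman volume form vanishes on a dense Zariski open subset.
\item Suppose that $V$ is defined over $\overline{\QQ}$ and is not of log general type. For every closed $Z\subsetneq V$ defined over $\overline\QQ$, there are a number field $L$ and a finite set of places $S$ such that $V\setminus Z$ contains infinitely many points of $\OO_{L,S}^r$.
\end{enumerate}
\end{coro}

We do not address the other half of these conjectures, namely that varieties of log general type are hyperbolic outside a proper closed subset.

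\section{Background}

We use the terminology of \cite{KM98} for pairs and their singularities. A klt Fano variety is a projective klt variety with ample anticanonical divisor.

\subsection{Families of $\Gm$-curves}

Since $\CC$ is uncountable, $\Gm$-uniruledness can be tested on points.

\begin{lemm}\label{lemm:countable}
Let $V$ be a variety of dimension $n\geq1$, and let $\Sigma\subset V(\CC)$ be the set of points lying on $\Gm$-curves. If $V$ is $\Gm$-uniruled, then $\Sigma$ contains a dense open subset. Otherwise $\Sigma$ lies in a countable union of proper closed subsets.
\end{lemm}

\begin{proof}
A dominant morphism $T\times\Gm\to V$ with $\dim T=n-1$ is non-constant on a general fiber over $T$. This gives the first assertion.

Let $\overline V$ be a projective compactification of $V$. For each $d>0$, the maps sending $\Gm$ into $V$ form a constructible subset of $\Mor_d(\PP^1,\overline V)$. So all $\Gm$-curves occur in countably many families $T\times\Gm\to V$, with $T$ smooth and every member non-constant. Suppose that one of these families is dominant. At a general point its differential is surjective and is non-zero in the direction of $\Gm$. Its restriction to a suitable smooth subvariety of $T$ of dimension $n-1$ is therefore \'etale at that point, and $V$ is $\Gm$-uniruled.
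\end{proof}

\subsection{Rescaling}

The next lemma is an algebraic form of the rescaling arguments of Mori and Brody.

\begin{lemm}\label{lemm:rescale}
Let $R$ be a discrete valuation ring with uniformizer $s$ and fraction field $K$. Let $P_1,\dots,P_r\in K[z]$ have constant terms in $R$, and assume that some $P_j$ is not in $R[z]$. After replacing $R$ by $R[s^{1/e}]$ and $s$ by $s^{1/e}$ for some $e$, there is an integer $a>0$ such that every $P_j(s^a\zeta)$ lies in $R[\zeta]$ and at least one of them is non-constant modulo $s$.
\end{lemm}

\begin{proof}
Let $v$ be the valuation. Take for $a$ the maximum of $-v(c)/i$, where $i\geq1$ and $c$ is a non-zero coefficient of $z^i$ in some $P_j$. This is a positive rational number, and it becomes an integer after adjoining a root of $s$.
\end{proof}

\section{Construction of $\Gm$-curves}

In this section we prove Theorem~\ref{theo:etale}. The first step shows that a map which is constant along a transversal vector field cannot meet the boundary on the special fiber alone.

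\begin{lemm}\label{lemm:extension}
Let $R\supset\CC$ be a discrete valuation ring with uniformizer $s$. Put $\Lambda=R[\zeta,1/q]$, where $q\in R[\zeta]$ is not divisible by $s$, and put
\[
\cS_\eta=\Spec\Lambda[1/s],\qquad \cS_0=\Spec\Lambda/s\Lambda .
\]
Let $\Phi:\cS_\eta\to V$ be a dominant morphism over $\CC$ to a variety, and assume that
\begin{itemize}
\item $\CC(V)\subset\Lambda_{(s)}$, so that reduction modulo $s$ gives a rational map $h:\cS_0\dashrightarrow V$; and
\item there is a derivation $\theta$ of $\Lambda$ which kills $\CC(V)$ and for which $\theta(s)$ is a unit modulo $s$.
\end{itemize}
Then $h$ is a morphism $\cS_0\to V$.
\end{lemm}

\begin{proof}
Fix a projective compactification $\overline V$ of $V$. Then $h$ extends to a morphism $\cS_0\to\overline V$. We must show that $h(y)\in V$ for each closed point $y\in\cS_0$.

Let $A$ be the completed local ring of $\Spec\Lambda$ at $y$. The derivation $\delta=\theta/\theta(s)$ extends continuously to $A$, and $\delta(s)=1$. The Taylor map
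\[
g\longmapsto\sum_{j\geq0}\frac{(-s)^j}{j!}\,\delta^j(g)
\]
is a ring homomorphism from $A$ onto $A_0=\ker\delta$ with kernel $sA$. Hence $A=A_0[[s]]$ and $\delta=\partial/\partial s$. This is Zariski's lemma; see \cite[Theorem 2]{Lip65}. The ring $A_0\cong A/sA$ is a discrete valuation ring.

We have $\Frac A\subset(\Frac A_0)((s))$, and the constants of $\partial/\partial s$ in the larger field are $\Frac A_0$. Thus $\CC(V)\subset\Frac A_0$. By properness this inclusion comes from a morphism $\psi:\Spec A_0\to\overline V$. Setting $s=0$, we see that $\psi$ is the restriction of $h$ to $\Spec A/sA$. So $\psi$ sends the closed point to $h(y)$.

The composite $\Spec A\to\Spec A_0\to\overline V$ agrees with $\Phi$ at the generic point, and hence on all of $\Spec A[1/s]$. If $\mathfrak m_0$ is the maximal ideal of $A_0$, then $\mathfrak m_0A$ is a prime ideal not containing $s$. It is therefore a point of $\Spec A[1/s]$ whose image is $h(y)$. Since $\Phi$ takes values in $V$, we conclude that $h(y)\in V$.
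\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:etale}]
Put $n=\dim V=\dim N$ and $E=\CC(N)$. By \'etaleness, $E(z)$ is a finite extension of $\CC(V)(z)$. Extend the $z$-adic valuation of $\CC(V)(z)$ to a valuation $w$ of $E(z)$. Then $w$ is discrete, $w(z)>0$, $w$ is trivial on $\CC(V)$, and the residue field $\kappa(w)$ is finite over $\CC(V)$. Let $u$ be the restriction of $w$ to $E$.

\smallskip
\noindent{\it Step 1: the limit curve.}
If $u$ were trivial, the valuation ring of $w$ would be $E[z]_{(z)}$. This ring would contain $\CC(V)$, so $\Phi$ would extend as a morphism to $V$ across the generic point of $N\times\{0\}$. The second hypothesis excludes this. Hence $u$ is non-trivial, and $\kappa(u)$ has transcendence degree at most $n-1$ over $\CC$. So there is a $w$-unit $\phi\in E(z)$ whose residue is transcendental over $\kappa(u)$.

Extend $w$ to $\overline E(z)$, where $\overline E$ is an algebraic closure of $E$. The value groups of $\overline E$ and $\overline E(z)$ are both $\QQ$. We can therefore factor
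\[
\phi=\alpha\prod_j\left(\frac{z-c_j}{b_j}\right)^{e_j},\qquad \alpha,b_j,c_j\in\overline E,
\]
in such a way that $\alpha$ and all the factors are $w$-units. One factor $\zeta=(z-c)/b$ must have transcendental residue over $\kappa(u)$. Replacing $N$ by a variety \'etale over it preserves the hypotheses, so we may assume $b,c\in E$.

Let $R$ be the valuation ring of $u$, with uniformizer $s$ and residue field $\kappa$. Since the residue of $\zeta$ is transcendental, $w(\sum a_i\zeta^i)=\min_i u(a_i)$ for $a_i\in E$. Thus
\[
\OO_w=R[\zeta]_{(s)},\qquad \kappa(w)=\kappa(\zeta).
\]
In particular $\kappa$ is finitely generated of transcendence degree $n-1$ over $\CC$.

As $z=c+b\zeta$ and $w(z)>0$, both $b$ and $c$ lie in $sR$. If $c/b\in R$, we translate $\zeta$ so that $c=0$, and we put $q_0=\zeta$. Otherwise $b/c\in sR$, and we put $q_0=z/c=1+(b/c)\zeta$. Define
\[
q=q_0\prod_{p\in\Gm\setminus C}(z-p),\qquad \Lambda=R[\zeta,1/q].
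\]
Each factor $z-p$ is congruent to $-p\neq0$ modulo $s$. In the notation of Lemma~\ref{lemm:extension}, we thus have $\cS_\eta=C_E$, while $\cS_0$ is either $\mathbb G_{m,\kappa}$ or $\Aff^1_\kappa$. Moreover $\Lambda=\Lambda[1/s]\cap\OO_w$.

\smallskip
\noindent{\it Step 2: the vector field.}
Let $\xi$ be the unique derivation of $E(z)$ which kills $\CC(V)$ and satisfies $\xi(z)=z$. It is the lift of the vector field $z\,\partial/\partial z$ along the \'etale map $(\Phi,z)$. So it is regular on $N\times C$, and it preserves $\Lambda[1/s]$.

By Hensel's lemma, the completion of $\OO_w$ is $\lambda[[y]]$ for a coefficient field $\lambda\supset\CC(V)$. We can choose the uniformizer $y$ so that $z=\beta y^e$ with $\beta\in\lambda^*$ and $e>0$. The derivation $\frac1e\,y\,\partial/\partial y$ of $\lambda((y))$ kills $\CC(V)$ and sends $z$ to $z$. Its restriction to the finite separable extension $E(z)$ of $\CC(V)(z)$ is therefore $\xi$. Since $s$ is also a uniformizer of $\OO_w$, we obtain
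\[
\xi(\OO_w)\subset s\OO_w,\qquad \frac{\xi(s)}{s}\equiv\frac1e\pmod{s\OO_w}.
\]
Hence $\theta=\xi/s$ preserves both $\Lambda[1/s]$ and $\OO_w$. It is thus a derivation of $\Lambda$, and $\theta(s)\equiv1/e$ modulo $s\Lambda$.

\smallskip
\noindent{\it Step 3: conclusion.}
Lemma~\ref{lemm:extension} shows that the inclusion $\CC(V)\subset\kappa(\zeta)$ comes from a morphism $\mathbb G_{m,\kappa}\to V$. It spreads out to a dominant morphism $T\times\Gm\to V$, where $T$ is a variety with function field $\kappa$. As $\dim T=n-1$, the variety $V$ is $\Gm$-uniruled.
\end{proof}

\section{Free curves on log Calabi--Yau pairs}

Throughout this section we fix the following data:
\begin{itemize}
\item a klt Fano variety $F$ of dimension $n\geq1$;
\item a reduced divisor $B$ such that $(F,B)$ is log canonical and $K_F+B\sim_\QQ0$; and
\item an open subset $F^\circ\subset F$ whose complement has codimension at least $2$, such that $F^\circ$ and $B\cap F^\circ$ are smooth.
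\end{itemize}
We put $V=F^\circ\setminus B$. The divisor $B$ is ample, so $F\setminus B$ is affine.

Choose a rational $m$-canonical form $\sigma$ on $F$ with divisor $-mB$. As $(F,B)$ is log canonical, $\sigma$ is a logarithmic pluricanonical form on any log resolution. Consequently, its pullback under a dominant generically finite rational map from a smooth variety has a pole of order at most $m$ along each prime divisor.

The variety $F\setminus B$ may contain affine lines through general points, because such lines can meet the singular locus. The next lemma says that they are never limits of curves in $V$.

\begin{lemm}\label{lemm:nolines}
Let $R$ be a discrete valuation ring essentially of finite type over $\CC$, with residue field $L$. Let $\cS\subset\Aff^1_R$ be an open subset containing the special fiber $\Aff^1_L$. Suppose that $\Phi:\cS\to F\setminus B$ is a morphism over $\CC$ which sends the generic fiber into $V$ and sends the origin of $\Aff^1_L$ to the generic point of $F$. Then $h=\Phi|_{\Aff^1_L}$ factors through $\Spec L$.
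\end{lemm}

\begin{proof}
The complement of $\Phi^{-1}(V)$ is a finite set of closed points of the special fiber, so it has codimension $2$ in the regular scheme $\cS$. Hence $\Phi^*\sigma$ extends to a section of the locally free sheaf $(\Omega^n_{\cS/\CC})^{\otimes m}$. Restricting to the special fiber, we see that $h^*\sigma$ is regular on all of $\Aff^1_L$.

Spread $h$ out to a dominant morphism $W\times\Aff^1\to F\setminus B$, where $W$ is smooth with function field $L$ and the pullback of $\sigma$ is regular. Suppose that $h$ is non-constant. As in Lemma~\ref{lemm:countable}, there is a smooth subvariety $W'\subset W$ of dimension $n-1$ such that $W'\times\Aff^1\to F$ is generically finite. The pullback of $\sigma$ is then a non-zero regular $m$-canonical form on $W'\times\Aff^1$. Locally on $W'$ it equals $g\cdot(\omega\wedge d\zeta)^{\otimes m}$, where $\omega$ generates $K_{W'}$ and $g$ is a polynomial in the coordinate $\zeta$ of $\Aff^1$. So it has a pole of order at least $2m$ along $W'\times\{\infty\}$. This contradicts the bound $m$ noted above.
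\end{proof}

\begin{theo}\label{theo:fano}
The variety $V=F^\circ\setminus B$ is $\Gm$-uniruled.
\end{theo}

\begin{proof}
\noindent{\it Step 1: a family of free curves.}
Theorem~\ref{theo:xu} gives a free rational curve in $F^{\mathrm{sm}}$. A general deformation of it lies in $F^\circ$ by \cite[II.3.7]{Kol96}. Let $M_0$ be the component of the space of free maps $\PP^1\to F^\circ$ containing these deformations. For $f\in M_0$ put
\[
k=\deg f^*B=-\deg f^*K_F>0 .
\]
Then $M_0$ is smooth of dimension $n+k$, with tangent space $H^0(\PP^1,f^*T_F)$ at $f$. Evaluation at any point of $\PP^1$ is a smooth morphism to $F^\circ$; see \cite[II.3.5]{Kol96}.

In particular, the preimage of $B$ in $M_0\times\PP^1$ is smooth. By generic smoothness we may shrink $M_0$ so that every $f$ meets $B$ transversally in $k$ points and satisfies $f(0)\in V$. Let $M$ be a connected component of the finite \'etale cover of $M_0$ which orders these points as $p_1,\dots,p_k$. Consider the morphism
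\[
\rho:M\longrightarrow(\PP^1)^k\times V,\qquad f\longmapsto(p_1,\dots,p_k,f(0)).
\]
Its source and target both have dimension $n+k$.

\smallskip
\noindent{\it Step 2: $\rho$ is generically finite.}
This is a bend-and-break argument in the manner of \cite{Mori79}. Suppose that the claim fails, so that every non-empty fiber of $\rho$ has positive dimension. Let $x$ be a geometric generic point of $F$, with values in an algebraic closure $\overline L$ of $\CC(F)$. Evaluation at $0$ is dominant. Hence there are a smooth affine curve $T$ over $\overline L$ and a non-constant family $(f_t)_{t\in T}$ of members of $M$ for which $f_t(0)=x$ and the points $p_i\in\PP^1(\overline L)\setminus\{0\}$ do not depend on $t$.

Let $g_1,\dots,g_r$ generate the algebra $\OO(F\setminus B)$, and put $Q(z)=\prod_{p_i\neq\infty}(1-z/p_i)$. For some $d$ we can write
\[
g_j(f_t(z))=P_j(z)/Q(z)^d,\qquad P_j\in\OO(T)[z],\qquad P_j(0)=g_j(x).
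\]
As the family is non-constant, some coefficient of some $P_j$ has a pole at a point $t_0$ of the smooth completion $\overline T$ of $T$. All these data are defined over a finite extension $L$ of $\CC(F)$. Let $R$ be the local ring of $\overline T$ at $t_0$ over $L$, with uniformizer $s$.

Apply Lemma~\ref{lemm:rescale} to the $P_j$, and substitute $z=s^a\zeta$. Since $Q(s^a\zeta)\equiv1$ modulo $s$, we obtain a morphism
\[
\Phi:\Spec R[\zeta,1/Q(s^a\zeta)]\longrightarrow F\setminus B
\]
whose source contains $\Aff^1_L$. It sends the generic fiber into $V$. On $\Aff^1_L$ it is non-constant and sends $0$ to $x$. This contradicts Lemma~\ref{lemm:nolines}.

\smallskip
\noindent{\it Step 3: an \'etale family.}
By Step 2 we may shrink $M$ so that $\rho$ is \'etale. For $f\in M$ put $\mathcal E_f=f^*T_{F^\circ}(-\log B)$. By transversality, this is the subsheaf of $f^*T_F$ of sections which are tangent to $B$ at $p_1,\dots,p_k$. It has rank $n$ and degree $0$.

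Let $\beta$ be a local equation of $B$ near $f(p_i)$, and let $v\in H^0(\PP^1,f^*T_F)$. Differentiating $\beta(f(p_i))=0$ in the direction $v$ gives
\[
d\beta(v(p_i))+(\beta\circ f)'(p_i)\,dp_i(v)=0,
\]
where $(\beta\circ f)'(p_i)\neq0$. So the kernel of the differential of $(p_1,\dots,p_k)$ is $H^0(\PP^1,\mathcal E_f)$. Since $d\rho$ is bijective, evaluation at $0$ identifies this kernel with $T_{f(0)}V$. The map
\[
H^0(\PP^1,\mathcal E_f)\otimes\OO_{\PP^1}\longrightarrow\mathcal E_f
\]
is thus an injection between bundles of the same rank and degree. It is therefore an isomorphism.

Let $N$ be a component of a non-empty fiber of $(p_1,\dots,p_k):M\to(\PP^1)^k$. It is smooth, with tangent space $H^0(\PP^1,\mathcal E_f)$ at $f$. Choose a new coordinate $z$ on $\PP^1$ with $p_1=0$, and put $C=\Gm\setminus\{p_2,\dots,p_k\}$. Let $\Phi:N\times C\to V$ be the evaluation map. For every $z\in C$ the map $H^0(\PP^1,\mathcal E_f)\to T_{f(z)}V$ is bijective, so $(\Phi,z)$ is \'etale. No member of $N$ extends across $0$ as a map to $V$, because $f(p_1)\in B$. Theorem~\ref{theo:etale} now applies.
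\end{proof}

\section{Existence of covering families}

We first produce the auxiliary Fano varieties. The argument is a standard use of the ACC theorems; compare \cite[Proposition 8.7]{DHP13} and \cite{Gon15}.

\begin{lemm}\label{lemm:mmp}
Let $X$ be a smooth projective variety and $D$ a reduced SNC divisor. Suppose that $K_X+D$ is pseudo-effective, and that $K_X+tD$ is not pseudo-effective for any $t\in[0,1)$. Then there are a birational contraction $\varphi:X\dashrightarrow X'$ and a Mori fiber space $X'\to Z$ with the following properties. A general fiber $F$ is a klt Fano variety, the divisor $B=(\varphi_*D)|_F$ is reduced, the pair $(F,B)$ is log canonical, and $K_F+B\sim_\QQ0$.
\end{lemm}

\begin{proof}
Choose rational numbers $t_i\in(0,1)$ increasing to $1$. Each pair $(X,t_iD)$ is klt. By \cite[Corollary 1.3.3]{BCHM10} there is a $(K_X+t_iD)$-MMP $\varphi_i:X\dashrightarrow X_i$ ending with a $\QQ$-factorial Mori fiber space $X_i\to Z_i$. Let $F_i$ be a general fiber and let $B_i=(\varphi_{i*}D)|_{F_i}$. Then $B_i$ is reduced, $(F_i,t_iB_i)$ is klt, and $-(K_{F_i}+t_iB_i)$ is ample.

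Since $X_i\to Z_i$ has relative Picard number one, $K_{F_i}$ and $B_i$ are numerically multiples of one ample class. The divisor $K_{X_i}+\varphi_{i*}D$ is pseudo-effective, so $K_{F_i}+B_i$ is a non-negative multiple of that class. It follows that $B_i$ is ample and that $K_{F_i}+s_iB_i\equiv0$ for some $s_i\in(t_i,1]$. In particular $F_i$ is a klt Fano variety.

The log canonical threshold of $B_i$ on $F_i$ lies in $[t_i,1]$. By the ACC for log canonical thresholds \cite[Theorem 1.1]{HMX14}, it equals $1$ for large $i$. So the pairs $(F_i,s_iB_i)$ are log canonical for large $i$, and they are numerically trivial. The set $\{s_i\}$ satisfies the descending chain condition, because $s_i\le1$ and $s_i\to1$. By the global ACC \cite[Theorem 1.5]{HMX14}, the $s_i$ then take finitely many values. Hence $s_i=1$ for large $i$.

Finally, a numerically trivial $\QQ$-Cartier divisor on a klt Fano variety is $\QQ$-linearly trivial by the base point free theorem.
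\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:criterion}]
Suppose that $U$ is $\Gm$-uniruled. After shrinking the parameter space $T$, we obtain a generically finite morphism $\Phi:T\times\PP^1\to X$, with $T$ smooth, such that $\Phi^{-1}(D)$ consists of $k\le2$ of the sections $T\times\{0\}$ and $T\times\{\infty\}$. Let $\Gamma$ be the class of a general member of the family. The logarithmic ramification formula gives $(K_X+D)\cdot\Gamma\le k-2$. If $k=0$, then $D\cdot\Gamma=0$ and $K_X\cdot\Gamma<0$. If $k>0$, then $D\cdot\Gamma>0$. In both cases $(K_X+tD)\cdot\Gamma<0$ for all $t<1$. The class $\Gamma$ is movable, so $K_X+tD$ is not pseudo-effective.

Conversely, assume that $K_X+tD$ is not pseudo-effective for any $t\in[0,1)$, and suppose that $U$ is not $\Gm$-uniruled. By Lemma~\ref{lemm:countable}, all $\Gm$-curves on $U$ lie in a countable union $\Sigma'$ of proper closed subsets of $X$.

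First suppose that $K_X+D$ is not pseudo-effective. By \cite[Theorem 0.2]{BDPP13} there is a covering family of integral curves on which $K_X+D$ has negative degree. Choose a member $\Gamma$ through a point outside $\Sigma'\cup D$. It meets $\Sigma'$ in a countable set. On the other hand, Theorem~\ref{theo:ct} shows that all but finitely many points of $\Gamma$ lie on $\Gm$-curves. This is a contradiction.

Now suppose that $K_X+D$ is pseudo-effective, and apply Lemma~\ref{lemm:mmp}. Since $\varphi$ is a birational contraction, there is an open subset $X'^\circ\subset X'$, with complement of codimension at least $2$, on which $\varphi^{-1}$ is an open immersion. It maps $X'^\circ\setminus\varphi_*D$ into $U$. For a very general fiber $F$, let $F^\circ$ be $F\cap X'^\circ$ with the singular loci of $F$ and $B$ removed. Then $F\setminus F^\circ$ has codimension at least $2$ in $F$, and $F^\circ\setminus B$ is a locally closed subvariety of $U$ which is not contained in $\Sigma'$. By Theorem~\ref{theo:fano} and Lemma~\ref{lemm:countable}, a dense open subset of $F^\circ\setminus B$ is covered by $\Gm$-curves in $U$. This is again a contradiction.
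\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:logCY}]
Choose an SNC compactification $(X,D)$ of $Y^{\mathrm{sm}}\setminus B$ with a birational morphism $X\to Y$. Then $D$ is the sum of the strict transform of $B$ and the exceptional divisors. A general complete intersection curve $\Gamma$ of high multiples of $H$ lies in the smooth locus over which $X\to Y$ is an isomorphism. Its lift to $X$ is movable, and for $t<1$ we have
\[
(K_X+tD)\cdot\Gamma=(K_Y+B)\cdot\Gamma-(1-t)\,B\cdot\Gamma<0 .
\]
So Theorem~\ref{theo:criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:affine}]
Let $V\subset\Aff^r$ be locally closed. Choose a projective resolution $U\to V$ and an SNC compactification $(X,D)$ of $U$ which maps to the closure of $V$ in $\PP^r$. A $\Gm$-curve through a general point of $V$ lifts to $U$ by properness. Hence Lemma~\ref{lemm:countable} shows that $V$ is $\Gm$-uniruled if and only if $U$ is.

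The pullback of the hyperplane at infinity is big and is supported on $D$, so $D$ is big. Therefore $K_X+D$ is big if and only if $K_X+tD$ is pseudo-effective for some $t\in[0,1)$. The equivalence of (1) and (2) now follows from Theorem~\ref{theo:criterion}.

Lemma~\ref{lemm:countable} shows that (3) implies (2). For the converse we take $V$ closed in $\Aff^r$ and adapt an argument which is well known for polynomial curves (\cite{Jel99}). Let $x\in V$, and translate so that $x=0$. Put $R=\CC[[s]]$ and $K=\CC((s))$, with valuation $v$. Choose an arc through $x$ whose generic point lies in the open set swept out by a covering family of $\Gm$-curves. After adjoining a root of $s$ and rescaling $z$, we obtain a non-constant map
\[
f=\sum_jc_jz^j:\mathbb G_{m,K}\longrightarrow V_K,\qquad c_j\in K^r,\qquad f(1)\in sR^r .
\]
Write $v(c_j)$ for the least valuation of a coordinate of $c_j$, and put $\mu=\min_jv(c_j)$. There are three cases.
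\begin{itemize}
\item If $\mu=0$, the reduction of $f$ is non-zero and vanishes at $z=1$, so it is non-constant.
\item If $\mu<0$, choose $d$ such that $z^df$ is a polynomial. Apply Lemma~\ref{lemm:rescale} to the coordinates of $(1+y)^df(1+y)$, viewed as polynomials in $y$. The reduction of $f(1+s^a\zeta)$ is a non-constant polynomial map vanishing at $\zeta=0$.
\item If $\mu>0$, we may assume that $c_j\neq0$ for some $j>0$, after inverting $z$ if necessary. Put $a=\min_{j>0}v(c_j)/j$, which we may take to be an integer after adjoining a root of $s$. The reduction of $f(s^{-a}\zeta)$ is a non-constant polynomial map vanishing at $\zeta=0$.
\end{itemize}
In each case the reduction takes values in $V$, since $V$ is closed. In the last two cases we restrict it to $\Aff^1\setminus\{1\}\cong\Gm$. Thus $x$ lies on a $\Gm$-curve.
\end{proof}

\section{Hyperbolicity of affine varieties}

We finish with the application stated in the introduction.

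\begin{proof}[Proof of Corollary~\ref{coro:hyperbolic}]
(1) Every closed subvariety of $V$ is affine. If it has positive dimension and is not of log general type, then Theorem~\ref{theo:affine} shows that each of its points lies on a $\Gm$-curve. Conversely, the closure of the image of a $\Gm$-curve is $\Gm$-uniruled, so it is not of log general type. For the last assertion, compose a $\Gm$-curve with $\exp:\CC\to\Gm$.

(2) Put $n=\dim V$, and take a dominant morphism $T\times\Gm\to V$ with $T$ smooth of dimension $n-1$. It is \'etale on a dense open subset, whose image is dense and open in $V$. For each $x$ in this image we get a holomorphic map $\mathbb D^{n-1}\times\CC\to V$ which sends the origin to $x$ and is non-degenerate there. Here $\mathbb D$ is the unit disc. Dilating the last coordinate gives maps from the unit polydisc with arbitrarily large Jacobian at the origin. So the Kobayashi--Eisenman volume form vanishes at $x$.

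(3) Choose $x\in(V\setminus Z)(\overline\QQ)$. By Theorem~\ref{theo:affine} there is a non-constant $r$-tuple $f$ of Laurent polynomials which maps $\Gm$ into $V$ and satisfies $f(1)=x$. Once the degrees are bounded, such tuples form a non-empty locally closed set defined over $\overline\QQ$. So we may assume that $f$ has algebraic coefficients. Choose $L$ and $S$ such that these coefficients and $1/2$ lie in $\OO_{L,S}$. The points $f(2^j)$, for $j\in\mathbb Z$, form an infinite subset of $V\cap\OO_{L,S}^r$. Only finitely many of them lie in $Z$, because $f(1)\notin Z$.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[BCHM10]{BCHM10}
C.~Birkar, P.~Cascini, C.~D. Hacon, and J.~McKernan.
Existence of minimal models for varieties of log general type.
{\it J. Amer. Math. Soc.}, 23:405--468, 2010.

\bibitem[BDPP13]{BDPP13}
S.~Boucksom, J.-P. Demailly, M.~P\u{a}un, and T.~Peternell.
The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension.
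{\it J. Algebraic Geom.}, 22:201--248, 2013.

\bibitem[CDY22]{CDY22}
B.~Cadorel, Y.~Deng, and K.~Yamanoi.
Hyperbolicity and fundamental groups of complex quasi-projective varieties.
arXiv:2212.12225, 2022.

\bibitem[CT26]{CT26}
J.-C. Chen and H.-H. Tseng.
On rational curves relative to a divisor.
arXiv:2611.05809, 2026.

\bibitem[DHP13]{DHP13}
J.-P. Demailly, C.~D. Hacon, and M.~P\u{a}un.
Extension theorems, non-vanishing and the existence of good minimal models.
{\it Acta Math.}, 210:203--259, 2013.

\bibitem[Gon15]{Gon15}
Y.~Gongyo.
Remarks on the non-vanishing conjecture.
In {\it Algebraic geometry in East Asia, Taipei 2011}, Adv. Stud. Pure Math. 65, 2015.

\bibitem[HMX14]{HMX14}
C.~D. Hacon, J.~McKernan, and C.~Xu.
ACC for log canonical thresholds.
{\it Ann. of Math. (2)}, 180:523--571, 2014.

\bibitem[Jav20]{Jav20}
A.~Javanpeykar.
The Lang--Vojta conjectures on projective pseudo-hyperbolic varieties.
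In {\it Arithmetic geometry of logarithmic pairs and hyperbolicity of moduli spaces}, CRM Short Courses. Springer, 2020.

\bibitem[Jel99]{Jel99}
Z.~Jelonek.
Testing sets for properness of polynomial mappings.
{\it Math. Ann.}, 315:1--35, 1999.

\bibitem[JLR25]{JLR25}
E.~Jovinelly, B.~Lehmann, and E.~Riedl.
Free curves and fundamental groups.
arXiv:2510.27031, 2025.

\bibitem[KM98]{KM98}
J.~Koll\'ar and S.~Mori.
{\it Birational geometry of algebraic varieties}.
Cambridge University Press, 1998.

\bibitem[KM99]{KM99}
S.~Keel and J.~McKernan.
Rational curves on quasi-projective surfaces.
{\it Mem. Amer. Math. Soc.}, 140(669), 1999.

\bibitem[Kob98]{Kob98}
S.~Kobayashi.
{\it Hyperbolic complex spaces}.
Springer, 1998.

\bibitem[Kol96]{Kol96}
J.~Koll\'ar.
{\it Rational curves on algebraic varieties}.
Springer, 1996.

\bibitem[KY23]{KY23}
S.~Keel and T.~Y. Yu.
The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus.
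{\it Ann. of Math. (2)}, 198:419--536, 2023.

\bibitem[Lan86]{Lang86}
S.~Lang.
Hyperbolic and Diophantine analysis.
{\it Bull. Amer. Math. Soc.}, 14:159--205, 1986.

\bibitem[Lip65]{Lip65}
J.~Lipman.
Free derivation modules on algebraic varieties.
{\it Amer. J. Math.}, 87:874--898, 1965.

\bibitem[LZ17]{LZ17}
S.~S.~Y. Lu and D.-Q. Zhang.
Positivity criteria for log canonical divisors and hyperbolicity.
{\it J. Reine Angew. Math.}, 726:173--186, 2017.

\bibitem[Miy01]{Miy01}
M.~Miyanishi.
{\it Open algebraic surfaces}.
CRM Monograph Series 12. Amer. Math. Soc., 2001.

\bibitem[Mor79]{Mori79}
S.~Mori.
Projective manifolds with ample tangent bundles.
{\it Ann. of Math. (2)}, 110:593--606, 1979.

\bibitem[Sva19]{Sva19}
R.~Svaldi.
Hyperbolicity for log canonical pairs and the cone theorem.
{\it Selecta Math. (N.S.)}, 25, 2019.

\bibitem[Voj87]{Vojta87}
P.~Vojta.
{\it Diophantine approximations and value distribution theory}.
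Lecture Notes in Math. 1239. Springer, 1987.

\bibitem[Xu26]{Xu26}
Z.~Xu.
Free rational curves on singular Fano varieties.
arXiv:2611.30137, 2026.

\end{thebibliography}

\end{document}
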